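\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\bC}{{\mathbf C}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bO}{{\mathbf O}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Alt}{\mathsf{A}}
\newcommand{\Sym}{\mathsf{S}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{conC}{Conjecture C}
\numberwithin{equation}{section}

\begin{document}

\title[Number of characters in a block]{Defect groups and the number of characters in a block}
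\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Brauer's Problem 21, block, defect group, irreducible module}
\subjclass[2020]{Primary 20C20, Secondary 20C15, 20E45}

\begin{abstract}
We show that a block of a finite group with $k\geq2$ irreducible characters has defect at most $ck(\log k)^6$, where the constant $c$ depends neither on the group nor on the prime. This gives a quantitative answer to Brauer's Problem 21 for arbitrary blocks, of the same shape as Pyber's answer to Brauer's Problem 3.
\end{abstract}

\maketitle

\section{Introduction}

E. Landau proved in 1903 that the order of a finite group $G$ is bounded in terms of its class number $k(G)$. Two of the problems in R. Brauer's list \cite{bra} grew out of this theorem. Problem 3 asks for a good bound. L. Pyber \cite{pyb} obtained
$$k(G)\geq c\,\frac{\log|G|}{(\log\log|G|)^8},$$
and the exponent $8$ was later lowered in \cite{kel} and \cite{bmt}. (All logarithms are to the base $2$ unless a base is shown.)

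Problem 21 asks for the block version of Landau's theorem: is the order of a defect group $D$ of a $p$-block $B$ bounded in terms of the number $k(B)$ of irreducible characters in $B$? B. K\"ulshammer \cite{kul} showed this for $p$-solvable groups. K\"ulshammer and G. Robinson \cite{kr} derived the general case from the Alperin--McKay conjecture and Zelmanov's solution of the restricted Burnside problem. The principal block case is due to A. Moret\'o, N. Rizo and A. A. Schaeffer Fry \cite{mrs}. Very recently, X. Fan \cite{fan} has obtained the finiteness statement for all blocks, together with the inequality $k(B)\geq2\sqrt{p-1}$ conjectured by L. H\'ethelyi and K\"ulshammer for blocks of positive defect.

This brings us to the block version of Problem 3: how large can $D$ be? We are not aware of any earlier bound for the defect that is polynomial in $k(B)$ and valid for all blocks, even for one fixed prime. Nothing better than a polynomial is possible, because there are groups of order $p^p$ with fewer than $p^3$ classes \cite{klg}. Our main result is an almost linear bound.

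\begin{thmA}
There is an absolute constant $c$ with the following property. If $B$ is a $p$-block of a finite group with defect group $D\neq1$ and $k=k(B)$, then
$$\log|D|\leq c\,k\bigl((\log k)^6+\log k\log p\bigr).$$
In particular, the defect of $B$ is at most $2ck(\log k)^6$.
\end{thmA}

The proof uses the classification of finite simple groups. It does not use Zelmanov's theorem, the counting conjectures, or \cite{fan}. If we bound $p$ by means of \cite{fan}, then Pyber's inequality extends to all blocks.

\begin{corB}
There is an absolute constant $c>0$ such that every block $B$ with a defect group $D$ of order at least $4$ satisfies
$$k(B)\geq c\,\frac{\log|D|}{(\log\log|D|)^6}.$$
\end{corB}

As far as we know, a bound of the form $ck^{1-\varepsilon}$ for the defect is open already for $p$-groups (see \cite{jai}). We do expect that the logarithms can be removed.

\begin{conC}
There is an absolute constant $c$ such that $|D|\leq c^{k(B)}$ for every block $B$ with defect group $D$.
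\end{conC}

Our starting point is the way in which T. M. Keller and Moret\'o \cite{km} bound the prime divisors of $|G:\bF(G)|$. For a group $H$ acting on a module $V$, they weigh the orbits on $V$ against the characters of $H$. If $H$ is small, there are many orbits. If $H$ has a large cyclic normal subgroup, there are many characters, unless $H$ induces many automorphisms on that subgroup, which in turn forces $V$ to be large. We carry out this comparison inside a block. The difficulty is that the relevant characters of $H$ are now projective, and a large group may have only one of them. We therefore count the projective Brauer characters of all the vector stabilizers at once. This count behaves well under reduction to primitive modules, and it bounds the field over which such a module is defined. (A reduction to primitive modules, for coprime actions, also appears in \cite{fan}.) As in \cite{pyb}, we then add up over the chief factors in a normal $p$-subgroup. The outer automorphisms of the components are controlled by a bound of P. Delsarte from coding theory.

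\section{Preliminaries}

Groups are finite and $p$ is a prime. For blocks and Brauer characters we follow \cite{nav}. We write $a\ll b$ if $a\leq cb$ for an absolute constant $c$. We put $\nu(X)=\log_p|X|_p$ and let $k_p(X)$ be the number of classes of $p$-elements of $X$. The number of orbits of $X$ on the nonzero vectors of a module $V$ is $n^*(X,V)$. If $N\trianglelefteq X$ and $\theta\in\IBr(N)$, then $l(X|\theta)=|\IBr(X|\theta)|$. Finally, $\FF$ is an algebraically closed field of characteristic $p$, and $1_B\in\FF G$ is the idempotent of the block $B$.

We begin with standard facts on blocks (see \cite[Chapters 4, 5 and 9]{nav}, and \cite[Chapter 7]{sam} for the last one).

\begin{lem}\label{blocks}
Let $B$ be a block of $G$ with defect group $D$.
\begin{enumerate}[(i)]
\item $k(B)$ is the sum, over representatives $u$ of the classes of $p$-elements, of the number of simple $\FF\bC_G(u)\Br_{\langle u\rangle}(1_B)$-modules. In particular, $|\IBr(B)|\leq k(B)$, and $D$ meets at most $k(B)$ classes of $G$.
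\item $D$ is a Sylow $p$-subgroup of the centralizer of some $p'$-element.
\item If $Q=\bO_p(G)$, then $Q\leq D$ and $1_B\in\FF\bC_G(Q)$.
\item Suppose that $B$ covers a $G$-invariant block $b$ of $N\trianglelefteq G$. Then $D\cap N$ is a defect group of $b$, so $G=N\bN_G(D\cap N)$. If no other block of $G$ covers $b$, then $DN/N$ is a Sylow $p$-subgroup of $G/N$.
\item If $G$ is a central product of subgroups $G_i$, then $D=\prod(D\cap G_i)$.
\end{enumerate}
\end{lem}

The next reduction is also well known.

\begin{thm}\label{red}
For every block there is a block $B$ of a group $G$, with the same number of irreducible characters and with isomorphic defect groups, such that:
\begin{enumerate}[(i)]
\item every block of a normal subgroup covered by $B$ is $G$-invariant;
\item if $B$ covers a nilpotent block of $N\trianglelefteq G$ (for instance, one with central defect group), then $N\leq\bZ(G)\bO_p(G)$.
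\end{enumerate}
\end{thm}

\begin{proof}
Among all blocks with the given invariants, choose one with $|G:Z|$ minimal, where $Z=\bO_{p'}(\bZ(G))$. The Fong--Reynolds theorem gives (i). In (ii) we may assume that $Z\leq N$. By the K\"ulshammer--Puig theorem \cite{kp}, $B$ is Morita equivalent to a block, with defect group isomorphic to $D$, of a central $p'$-extension of a group of order $|G:N||D\cap N|$. Minimality yields $N=Z\times(D\cap N)$.
\end{proof}

\begin{lem}\label{easy}
Let $Y\leq X$.
\begin{enumerate}[(i)]
\item If $N\trianglelefteq X$, $N\leq Y$ and $\theta\in\IBr(N)$ is $X$-invariant, then $l(Y|\theta)\leq|X:Y|\,l(X|\theta)$.
\item $k_p(Y)\leq|X:Y|\,k_p(X)$.
\item If $L$ is a component of $X$ with at most $t$ conjugates and $\chi\in\IBr(X)$, then the constituents of $\chi_L$ lie in at most $t$ orbits of $\Aut(L)$.
\item If $Z\leq\bZ(X)$ and $y$ is a $p'$-element, then $\bC_X(y)/Z$ has $p'$-index in $\bC_{X/Z}(yZ)$.
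\end{enumerate}
\end{lem}

\begin{proof}
(i) To each simple $\FF Y$-module $U$ over $\theta$ assign a simple quotient $M$ of the induced module. Then $M$ lies over $\theta$, $U$ embeds in $M$, and $\dim U\geq\dim M/|X:Y|$. So each $M$ is assigned at most $|X:Y|$ times.

(ii) The $Y$-class of $g^x$ depends only on $g$ and the coset $xY$.

(iii) The constituents of $\chi$ on the normal closure of $L$ are the conjugates of a single character, and this character is homogeneous on each conjugate of $L$.

(iv) On the preimage of $\bC_{X/Z}(yZ)$, the map $g\mapsto[y,g]$ is a homomorphism whose image has exponent dividing the order of $y$.
\end{proof}

We need the usual description of primitive linear groups in the following form.

\begin{lem}\label{prim}
Let $W$ be a vector space over a finite field $K_0$ of characteristic $p$, let $y=\log|W|$, and let $H\leq\GL(W)$ be irreducible and primitive. Then $H$ normalizes a field $K$, with $K_0\subseteq K\subseteq\End(W)$, for which the following holds. Put $e=\dim_KW$ and $Z=H\cap K$, and let $L_1,\dots,L_s$ be the components of $H_0=\bC_H(K)$.
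\begin{enumerate}[(i)]
\item $W$ is a sum of copies of an absolutely irreducible $KL_i$-module of dimension $e_i\geq2$, and $e_1\cdots e_s\leq e$. Also, $\bZ(L_i)\leq Z$.
\item $|H:H_0|\leq y$ and $\log|H:ZL_1\cdots L_s|\ll\log(2e)\log(2y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $K$ maximal among the fields that contain $K_0$ and are normalized by $H$. Then $|H:H_0|\leq|\Aut(K)|\leq y$. Let $M\trianglelefteq H$ with $M\leq H_0$. Since $MK^\times$ is normal in the primitive group $HK^\times$, it spans a simple algebra. The center of this algebra is $K$, by maximality, so it is a full matrix algebra over $K$. In particular, $M\leq Z$ if $M$ is abelian. For $M=L_1\cdots L_s$, the algebra is the tensor product of the $K$-spans of the $L_i$, and (i) follows.

The characteristic abelian subgroups of the $p'$-group $F=\bF(H_0)$ lie in $Z$. Hence $F$ has class at most $2$ and $|F:Z|\leq e^2$. Thus at most $e^{2+4\log e}$ automorphisms of $F$ centralize $Z$. Since $H_0/Z$ acts faithfully on $FL_1\cdots L_s$, we get
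$$|H_0:ZL_1\cdots L_s|\leq e^{2+4\log e}\,s!\prod|\Out(L_i)|.$$
Now $s\leq\log e$, $e\leq y$ and $|\Out(L_i)|\ll\log|L_i|\leq y^2$. This gives (ii).
\end{proof}

Delsarte \cite{del} proved that a code in $\FF_p^{\,t}$ with at most $s$ nonzero Hamming distances has at most $\sum_{i\leq s}\binom ti(p-1)^i\leq(tp)^s$ words. We use this as follows.

\begin{lem}\label{code}
Suppose that $G$ acts on a direct product of $t\geq1$ cyclic groups, permuting the factors. If $A$ is an invariant $p$-subgroup on which $G$ has at most $k$ orbits, then $\log|A|\leq k\log(tp)$.
\end{lem}

\begin{proof}
Let $A_j=\{a\in A: a^{p^j}=1\}$ and let $s_j$ be the number of orbits on $A_j\setminus A_{j-1}$. The map $a\mapsto a^{p^{j-1}}$ identifies $A_j/A_{j-1}$ with a linear code in $\FF_p^{\,t}$. As $G$ preserves Hamming weights, this code has at most $s_j$ nonzero weights. Hence $|A_j:A_{j-1}|\leq(tp)^{s_j}$, and $\sum s_j\leq k$.
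\end{proof}

\section{Simple groups}

If $S$ is a simple group of Lie type, then $r$ denotes the rank of the ambient algebraic group and $q$ the usual field parameter. (For the Suzuki and Ree groups, the field has $q^2$ elements.) Thus $\log|S|\ll r^2\log q$ and $|\Out(S)|\ll r\log q$. Finitely many simple groups can be ignored in all the estimates of this section.

The first lemma summarizes known results. Part (i) comes from Steinberg's tensor product theorem \cite[\S5.4]{kl}, part (ii) from the Landazuri--Seitz bounds \cite[\S5.3]{kl}, and part (iii) from \cite{jam, wag}.

\begin{lem}\label{deg}
Let $L$ be quasisimple and $S=L/\bZ(L)$. Let $U$ be a faithful absolutely irreducible $KL$-module of dimension $e$, where $K$ is a finite field of characteristic $p$.
\begin{enumerate}[(i)]
\item If $S$ is of Lie type in characteristic $p$, then $r\leq e$ and $\log q\ll\log e\log|K|$.
\item If $S$ is neither alternating nor of Lie type in characteristic $p$, then $\log|S|\ll(\log e)^2$.
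\item If $S=\Alt_n$, then either $n\ll\sqrt e$, or $n>6$, $L=S$ and $U$ is the fully deleted permutation module. In both cases $n\ll e$.
\end{enumerate}
\end{lem}

\begin{lem}\label{def}
Let $L$ be quasisimple, with $S=L/\bZ(L)$ of Lie type in characteristic $p$.
\begin{enumerate}[(i)]
\item If $\Aut(S)$ has $a$ orbits on the $p$-elements of $S$, then $r\ll(\log a)^2$.
\item Let $\mathcal X$ be either $\IBr(L|\mu)$ for some $\mu\in\IBr(\bZ(L))$, or $\IBr(b)$ for a block $b$ with noncentral defect group. If $\mathcal X$ meets at most $a$ orbits of $\Aut(L)$, then $r\log q\ll\log(2a)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $r>8$, so $S$ is classical. The classical group has a Levi subgroup that contains some $\SL_m$ with $m\geq r/3$. The partitions of $m$ give unipotent elements with different Jordan forms on the natural module. Hence $\sqrt m\ll\log a$.

(ii) We may assume that $L$ is a central quotient of the simply connected group. This group has $q^r$ irreducible Brauer characters. Those with a given central character, apart from the Steinberg character, form one block \cite{hum}.

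If the center is not trivial, the characters are labelled by the weights $\sum a_j\omega_j$ with $0\leq a_j<q$, and the central character is the restriction of the weight. The center is a four-group or is cyclic of order at most $q+1$. So any central character can be reached by adjusting two of the $a_j$: those at the end nodes in type $A$, at the spin nodes in type $D$, and at the minuscule nodes in the other types. This gives at least $q^{r-2}$ weights for each central character. If $r\leq2$, then the center has order at most $3$ and there are at least $\lfloor q/3\rfloor$ such weights. As $\mathcal X$ is not empty, in all cases
$$q^{r/3}\ll|\mathcal X|\leq a|\Out(S)|\ll a\,r\log q.$$
The result follows.
\end{proof}

For the remaining simple groups, the only property of defect groups that we need is Lemma \ref{blocks}(ii).

\begin{thm}\label{cross}
Let $S$ be a nonabelian simple group that is not of Lie type in characteristic $p$. Let $y\in S$ be a $p'$-element and let $P$ be a Sylow $p$-subgroup of $\bC_S(y)$. If $P\setminus\{1\}$ meets $\kappa$ orbits of $\Aut(S)$, then $\nu(P)\ll\kappa$.
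\end{thm}

\begin{proof}
We may assume that $\kappa\geq1$. The exponent of $P$ is at most $p^\kappa$. If $S$ is of Lie type with $r\leq8$, then $P$ normalizes a maximal torus of the algebraic group \cite[II.5.16]{ss}. So $P$ has an abelian subgroup of rank at most $8$ and bounded index, and we are done.

Suppose that $S=\Alt_n$ with $n>6$. Let $y$ have $m_j$ cycles of length $j$, and put $h=\sum\lfloor m_j/p\rfloor$. Then $\nu(P)\leq2h$. Also, $\bC_{\Sym_n}(y)$ contains elements $g_1,\dots,g_h$ of order $p$ with disjoint supports, each permuting $p$ cycles of $y$. They all have the same sign. The products $g_1\cdots g_{2i}$ are therefore $p$-elements of $\bC_S(y)$, and their supports have different sizes. Hence $\kappa\geq\lfloor h/2\rfloor$, as required.

It remains to treat the classical groups with $r>8$. Let $U$ be the natural module and $n=\dim U$. Let $\Gamma$ be the full linear, unitary, symplectic or orthogonal group, and let $\Omega=\Gamma'$. Thus $S=\Omega/\bZ(\Omega)$, and $\Gamma/\Omega$ is generated by two elements. Lift $y$ to a $p'$-element $\hat y\in\Omega$ and take a Sylow $p$-subgroup $\hat P$ of $\bC_\Gamma(\hat y)$. By Lemma \ref{easy}(iv), we may assume that $P$ is the image of $\hat P\cap\Omega$.

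The span $\mathcal A$ of $\hat P$ in $\End(U)$ is a semisimple algebra that commutes with $\hat y$. Therefore $\hat P$ is a Sylow subgroup of $\mathcal A\cap\Gamma$. If $U$ carries a form, then $\mathcal A$ is closed under the adjoint map $*$. It follows that $\mathcal A\cap\Gamma$ is a direct product of full classical groups over extension fields. (If $q$ is even, then $|\hat P|$ is odd, so only linear and unitary factors occur. These preserve the quadratic form, if there is one, because on $[U,\hat P]$ it equals $(uc,u)$ for a central element $c$ of $\mathcal A$ with $c+c^*=1$ on that subspace.)

By \cite{wei, cf}, $\hat P$ is a direct product of wreath products $R\wr P_m$ in their natural actions. Here $R$ has a nontrivial cyclic subgroup of index at most $2$, and $P_m$ is a Sylow $p$-subgroup of $\Sym_m$. Consequently there are a decomposition $U=U_0\oplus U_1\oplus\dots\oplus U_h$ and a subgroup
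$$T=T_1\times\dots\times T_h\leq\hat P\quad\text{with}\quad|\hat P:T|\leq p^{2h},$$
where $T_j$ is cyclic of order $p^{a_j}>1$, stabilizes $U_j$ and centralizes the other summands.

Let $J\subseteq\{1,\dots,h\}$ satisfy $\sum_{j\in J}\dim U_j<n/2$. Renumber so that $J=\{1,\dots,m\}$ and $a_1\geq\dots\geq a_m$. We claim that
\begin{equation}\label{tail}
a_3+a_4+\dots+a_m\leq3\kappa.
\end{equation}
For $3i\leq m$, the group $T_{3i-2}T_{3i-1}T_{3i}$ has a homocyclic subgroup of rank $3$ and exponent $p^{a_{3i}}$. Its image in $\Gamma/\Omega$ has rank at most $2$, so it contains some $g_i\in\Omega$ of order $p^{a_{3i}}$. Start with $\prod g_i$ and repeatedly replace one nontrivial factor by its $p$th power. This produces $\sum_i a_{3i}$ nontrivial elements on which the function
$$f(g)=\sum_{j\geq0}\dim[U,g^{p^j}]$$
takes different values. Each of them fixes a subspace of dimension greater than $n/2$ pointwise.

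The automorphisms of $S$ are induced by semilinear maps and, in the linear case, the inverse transpose. These preserve $f$ and the dimension of the fixed space. Suppose that two of our elements satisfy $g^\alpha=zg'$, with $\alpha$ such an automorphism and $z$ a scalar. The large fixed spaces force $z=1$, and then $f(g)=f(g')$ and $g=g'$. Thus $\sum_i a_{3i}\leq\kappa$, which implies (\ref{tail}).

At most four indices $j\geq1$ have $\dim U_j\geq n/4$. The others can be divided into at most five sets $J$ as above. So, after omitting at most $14$ of the $T_j$, the product $T^*$ of the rest satisfies $\nu(T^*)\leq15\kappa$. In particular, $h\leq15\kappa+14$. The image of $T\cap\Omega$ in $P$, taken modulo the image of $T^*\cap\Omega$, is abelian of rank at most $14$ and exponent at most $p^\kappa$. We conclude that $\nu(P)\leq2h+15\kappa+14\kappa\ll\kappa$.
\end{proof}

\section{Linear groups: the field}

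Let $V\neq0$ be a finite $X$-module in characteristic $p$. Suppose that $N\trianglelefteq X$ acts trivially on $V$ and that $\theta\in\IBr(N)$ is $X$-invariant. We define
$$w(X,\theta,V)=\sum_v l(\bC_X(v)|\theta),$$
where $v$ runs over representatives of all the orbits of $X$ on $V$, including $v=0$. This number is at least $l(X|\theta)+n^*(X,V)$.

\begin{lem}\label{w}
With this notation, the following hold.
\begin{enumerate}[(i)]
\item If $N\leq Y\leq X$ and $W\neq0$ is a $Y$-submodule of $V$, then $w(Y,\theta,W)\leq|X:Y|^2\,w(X,\theta,V)$.
\item Let $C=\bC_X(V)$, and let $\varphi\in\IBr(C)$ have inertia group $I$. Then $w(I,\varphi,V)$ is the number of pairs $(v,\psi)$, where $v$ runs over representatives of the $X$-orbits and $\psi\in\IBr(\bC_X(v))$ lies over an $X$-conjugate of $\varphi$. In particular, $w(I,\varphi,V)\leq w(X,\theta,V)$ if $\varphi$ lies over $\theta$.
\end{enumerate}
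\end{lem}

\begin{proof}
An $X$-orbit splits into at most $|X:Y|$ orbits of $Y$, and $|\bC_X(v):\bC_Y(v)|\leq|X:Y|$. So (i) follows from Lemma \ref{easy}(i).

By the Clifford correspondence, both numbers in (ii) equal $\sum l(X_{v,\varphi'}|\varphi')$. Here $(v,\varphi')$ runs over representatives of the $X$-orbits of pairs consisting of a vector and a conjugate of $\varphi$, and $X_{v,\varphi'}$ is the stabilizer of the pair.
\end{proof}

We can now compare orbits with characters. The module in the next theorem need not be faithful or completely reducible.

\begin{thm}\label{field}
Suppose that $V$ is a $K_0X$-module, where $K_0$ is a finite field of characteristic $p$, and put $a=w(X,\theta,V)(\log|V|)^2$. Then $\log|K_0|\ll\log a$.
\end{thm}

\begin{proof}
By Lemma \ref{w}, none of the following operations increases $a$.
\begin{enumerate}[(a)]
\item Replace $V$ by a proper nonzero $K_0X$-submodule.
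\item If $N<C=\bC_X(V)$, replace $(X,N,\theta)$ by $(I,C,\varphi)$, where $\varphi\in\IBr(C|\theta)$ has inertia group $I$.
\item If $V$ is induced from a $K_0Y$-module $W$ with $N\leq Y<X$, replace $(X,V)$ by $(Y,W)$.
\end{enumerate}
Each of them decreases $|V||X:N|$. Hence we may assume that $H=X/N$ is faithful, irreducible and primitive on $V$. From now on we only use that $l(X|\theta)$, the number of orbits on $V$, and $2\log|V|$ are all at most $a$. Passing to an isomorphic modular character triple \cite[Chapter 8]{nav}, we may assume that $N$ is a central $p'$-subgroup of $X$.

Apply Lemma \ref{prim} to $H$, and write $S_i=L_i/\bZ(L_i)$ and $Y/N=ZL_1\cdots L_s$. Then
$$\log|X:Y|\ll e\log a.$$
The preimage $\tilde Z$ of the cyclic group $Z$ is an abelian $p'$-group. The derived subgroup $\tilde L_i$ of the preimage of $L_i$ is a component of $X$, so it centralizes $\tilde Z$. Therefore $\tilde Z$ is central in $Y$. Since $\theta$ has $|Z|$ extensions to $\tilde Z$, Lemma \ref{easy}(i) gives
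$$|Z|\leq l(Y|\theta)\leq a|X:Y|.$$

Next, we claim that $\log|S_i|\ll e_i\log a$ for every $i$. As $e_i\leq a$, this is clear from Lemma \ref{deg} unless $S_i$ is of Lie type in characteristic $p$. In that case, extend $\theta$ to $\tilde Z$ and let $\mu$ be the restriction of this extension to $\bZ(\tilde L_i)$. Every member of $\IBr(\tilde L_i|\mu)$ extends to a character of $N\tilde L_i$ over $\theta$, and so lies under a member of $\IBr(X|\theta)$. By Lemma \ref{easy}(iii), $\IBr(\tilde L_i|\mu)$ meets at most $sa\leq a^2$ orbits of $\Aut(\tilde L_i)$. Lemma \ref{def}(ii) now gives $r\log q\ll\log a$. Since $r\leq e_i$, the claim follows.

As $\sum e_i\leq e$, we have shown that $\log|H|\ll e\log a$. On the other hand, $H$ has at most $a$ orbits on $V$, so
$$|K_0|^e\leq|V|\leq a|H|.$$
Taking logarithms and dividing by $e$ completes the proof.
\end{proof}

\section{Linear groups: the order}

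Once the field is bounded, it suffices to count orbits and $p$-elements. The bound below is linear in the number of orbits, which will allow us to add over a chief series.

\begin{thm}\label{order}
Let $V$ be an irreducible $\FF_pX$-module and $H=X/\bC_X(V)$. Let $\varphi\in\IBr(\bC_X(V))$ have inertia group $I$. If $w(I,\varphi,V)\leq k$ and $k_p(H)\leq k$, then
$$\log|V|+\log|H|\ll n^*(H,V)(\log k)^6.$$
\end{thm}

\begin{proof}
Put $x=\log|V|$, $\Lambda=\log(kx)$ and $\kappa=n^*(H,V)$. Note that $\kappa\leq n^*(I,V)<k$. Write $V=W_1\oplus\dots\oplus W_m$, where $H$ permutes the summands transitively and the stabilizer of $W=W_1$ induces a primitive irreducible group $J$ on $W$. Put $y=\log|W|=x/m$ and $\kappa_0=n^*(J,W)$.

Vectors of $W$ that are conjugate under $H$ are conjugate under $J$. Given $0\neq v\in W$ and $1\leq j\leq m$, there is a vector with exactly $j$ nonzero components, all of them $H$-conjugate to $v$. Its $H$-orbit determines $j$ and the $J$-orbit of $v$. Hence
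\begin{equation}\label{mk}
m\kappa_0\leq\kappa.
\end{equation}

Apply Lemma \ref{prim} to $J$, with $K_0=\FF_p$, and put $S_i=L_i/\bZ(L_i)$. The elements of $I$ that stabilize $W$ and act $K$-linearly on it form a subgroup $I_0$ of index at most $my=x$. Thus $w(I_0,\varphi,W)\leq kx^2$, and Theorem \ref{field} yields
$$\log|Z|\leq\log|K|\ll\Lambda.$$
Also, $\log|J:ZL_1\cdots L_s|\ll\Lambda^2$ and $s\leq\sum\log e_i\leq\Lambda$. It remains to estimate the $|S_i|$.

Suppose that $S_i$ is of Lie type in characteristic $p$. By Lemma \ref{easy}(ii), $k_p(J)\leq mk\leq kx$. Noncentral elements of $L_i$ that are conjugate in $J$ are conjugate in $\bN_J(L_i)$, so Lemma \ref{def}(i) gives $r\ll\Lambda^2$. By Lemma \ref{deg}(i), $\log q\ll\Lambda\log e_i$. Hence $\log|S_i|\ll\Lambda^5\log e_i$. By Lemma \ref{deg}(ii), the same bound holds for all the other nonalternating $S_i$. The sum of $\log|S_i|$ over the nonalternating factors is therefore $\ll\Lambda^6$.

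Now suppose that $S_i=\Alt_n$. We claim that $n\ll\sqrt y+\Lambda\kappa_0$. By Lemma \ref{deg}(iii), we may assume that $n>6$, that $L_i=\Alt_n$, and that $W$ contains the fully deleted permutation module for $L_i$. For $1\leq j\leq n/6$, let $u_j\in W$ correspond to the vector $(1,-1,\dots,1,-1,0,\dots,0)$ with $2j$ nonzero entries. The largest orbit of $\bC_{L_i}(u_j)$ on the $n$ points has length $n-2j$. So these stabilizers are pairwise nonconjugate under $\Aut(L_i)$, and the $u_j$ lie in different orbits of $\bN_J(L_i)$. This subgroup has index at most $s$ in $J$, whence $\lfloor n/6\rfloor\leq s\kappa_0$. This proves the claim. We also have $\log n\ll\Lambda$, so $\log|S_i|\ll\Lambda\sqrt y+\Lambda^2\kappa_0$.

Altogether,
$$\log|J|\ll\Lambda^2\sqrt y+\kappa_0\Lambda^6.$$
Since $|W|\leq(\kappa_0+1)|J|$, the same estimate holds for $y$. It follows that $y\ll\kappa_0\Lambda^6$, and then that $\log|J|\ll\kappa_0\Lambda^6$. Using (\ref{mk}) and $|H|\leq m!\,|J|^m$, we obtain
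$$x+\log|H|\ll\kappa\Lambda^6.$$
In particular, $x\ll k(\log(kx))^6$. This forces $\Lambda\ll\log k$, and the theorem follows.
\end{proof}

\section{Proof of Theorem A}

In this section $B$ is a block of $G$ as in Theorem \ref{red}, with defect group $D\neq1$. We put $k=k(B)\geq2$ and $Q=\bO_p(G)$. We deal with $Q$ first.

\begin{thm}\label{normal}
Let $R$ be the intersection of the centralizers in $G$ of the factors of a $G$-chief series of $Q$, with $R=G$ if $Q=1$. Then
$$\log|Q|+\log|G:R|\ll k(\log k)^6.$$
\end{thm}

\begin{proof}
By Lemma \ref{blocks}(iii) and Theorem \ref{red}(i), $1_B$ is a block idempotent of $\bC_G(Q)$. So $B$ is the only block covering this block. By Lemma \ref{blocks}(iv), $D$ maps onto a Sylow $p$-subgroup of $G/\bC_G(Q)$. Hence $k_p(G/\bC_G(Q))\leq k$.

Let $V=Q_1/Q_2$ be a factor of the series, and put $X=G/Q_2$ and $C=\bC_X(V)$. We have just seen that $k_p(X/C)\leq k$. Since $Q_2$ is a $p$-group, the image $f$ of $1_B$ in $\FF X$ is a nonzero central idempotent. It lies in $\FF C$, and the blocks of $X$ that occur in it have at most $k$ irreducible characters in total. For $v\in V$ we have $\Br_{\langle v\rangle}(f)=f$. Apply Lemma \ref{blocks}(i) to these blocks. As $v$ runs over representatives of the orbits on $V$, the algebras $\FF\bC_X(v)f$ have at most $k$ simple modules in total.

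Choose $\varphi\in\IBr(C)$ afforded by a simple $\FF Cf$-module, and let $I$ be its inertia group. Then $f$ acts as the identity on every simple $\FF\bC_X(v)$-module lying over a conjugate of $\varphi$. By Lemma \ref{w}(ii), $w(I,\varphi,V)\leq k$. Theorem \ref{order} now gives
$$\log|V|+\log|G:\bC_G(V)|\ll n^*(G,V)(\log k)^6.$$
The sum of the numbers $n^*(G,V)$ over the series is at most the number of classes of $G$ in $Q$. This is at most $k$, because $Q\leq D$. The result follows by adding up.
\end{proof}

Next, we turn to the components.

\begin{thm}\label{layer}
Let $E$ be the product of the components $L_1,\dots,L_t$ of $G$. Then
$$\log|D:\bC_D(E)|\ll k(\log k)^2+k\log p.$$
\end{thm}

\begin{proof}
We may assume that $t\geq1$. The block $B$ covers a unique block of $E$, which covers a unique block $b_i$ of $L_i$. The group $G$ permutes the $b_i$, and $D\cap L_i$ is a defect group of $b_i$. Let $P_i$ be its image in $S_i=L_i/\bZ(L_i)$. If $P_i=1$, then by Lemma \ref{blocks}(v) the block $B$ covers a block of the normal closure of $L_i$ with central defect group, contrary to Theorem \ref{red}(ii). So the number $\kappa_i$ of $\Aut(S_i)$-orbits that meet $P_i\setminus\{1\}$ is positive.

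Consider a $G$-orbit of $m$ components that contains $L_i$. For each of the $\kappa_i$ orbits above and each $1\leq j\leq m$, there is an element of $P_1\times\dots\times P_t$ with exactly $j$ nontrivial coordinates, all in these $m$ factors and all of the given type. Different choices give elements that are not $G$-conjugate. By Lemma \ref{blocks}(i),
$$t\leq\kappa_1+\dots+\kappa_t\leq k.$$

If $S_i$ is not of Lie type in characteristic $p$, then $\nu(P_i)\ll\kappa_i$ by Lemma \ref{blocks}(ii), Lemma \ref{easy}(iv) and Theorem \ref{cross}. Suppose that it is. Every member of $\IBr(b_i)$ lies under a member of $\IBr(B)$, so $\IBr(b_i)$ meets at most $tk\leq k^2$ orbits of $\Aut(L_i)$. By Lemma \ref{def}(ii), $r\log q\ll\log k$, and hence $\log|S_i|\ll(\log k)^2$.

Put $M_0=E\bC_G(E)$. By parts (iv) and (v) of Lemma \ref{blocks}, the image of $D\cap M_0$ in $M_0/\bC_G(E)=\prod S_i$ is $\prod P_i$. Thus
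\begin{equation}\label{inner}
\log|D\cap M_0:\bC_D(E)|\ll k(\log k)^2+k\log p.
\end{equation}

It remains to account for the outer automorphisms. The diagonal, field and graph automorphisms provide a series
$$1=O_{i,0}\leq O_{i,1}\leq O_{i,2}\leq O_{i,3}=\Out(S_i)$$
of normal subgroups in which each factor is cyclic or has order at most $6$. (If $S_i$ is alternating or sporadic, then $|\Out(S_i)|\leq4$.) We use corresponding series for isomorphic $S_i$. Let $M_j\trianglelefteq G$ consist of the elements that normalize every $L_i$ and induce an element of $O_{i,j}$ on $S_i$. For $j=0$, this is the group $M_0$ above.

Fix $j\in\{1,2,3\}$. There is a natural $G$-equivariant homomorphism from $M_j$ to the product of those factors $O_{i,j}/O_{i,j-1}$ that are cyclic. Let $A$ be the image of $D\cap M_j$. The target is abelian and $G=M_j\bN_G(D\cap M_j)$, so $A$ is $G$-invariant. Since $D$ meets at most $k$ classes, $G$ has at most $k$ orbits on $A$. By Lemma \ref{code},
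$$|D\cap M_j:D\cap M_{j-1}|\leq6^t|A|\leq(6kp)^k.$$
Finally, $|G:M_3|\leq t!\leq k^k$. Together with (\ref{inner}), these bounds prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{red}, we may assume that we are in the situation of this section. Then $\bO_{p'}(G)$ is central, so the generalized Fitting subgroup of $G$ is $\bZ(G)QE$. Let $M=\bC_R(E)\trianglelefteq G$. Since $M$ stabilizes a series of $Q$, the quotient $M/\bC_M(Q)$ is a $p$-group. Also, $\bC_M(Q)$ centralizes the generalized Fitting subgroup, so it lies in $\bF(G)=\bZ(G)Q$. Thus $M$ is a $p$-group modulo a central subgroup, and hence it is nilpotent. It follows that $D\cap M\leq Q$ and
$$|D|\leq|Q|\,|G:R|\,|D:\bC_D(E)|.$$
Theorems \ref{normal} and \ref{layer} give
$$\log|D|\ll k(\log k)^6+k\log p,$$
which is slightly stronger than the first assertion. The second follows on dividing by $\log p$.
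\end{proof}

\begin{proof}[Proof of Corollary B]
By \cite[Theorem 1.2]{fan}, $k=k(B)\geq2\sqrt{p-1}$. So $\log p\ll\log k$, and Theorem A gives $\log|D|\ll k(\log k)^6$. We may assume that $k\leq\log|D|$. Then $\log k\leq\log\log|D|$, and the result follows.
\end{proof}

\section{Characters of height zero}

Theorem A has no direct analogue for the number $l(B)$ of irreducible Brauer characters or for the number $k_0(B)$ of characters of height zero. Indeed, the unique block of a $p$-group of maximal class has $l(B)=1$ and $k_0(B)=p^2$, whatever its defect. For characters of height zero, the natural group to consider is $D/D'$.

\begin{que}
Are there absolute constants $c$ and $a$ such that every block $B$ with defect group $D\neq1$ satisfies
$$\log|D:D'|\leq c\,k_0(B)(\log k_0(B))^a\,?$$
\end{que}

Our proof counts characters through Lemma \ref{blocks}(i), which does not record their heights, so it does not answer this question.

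\end{document}
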